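\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\A{\mathbb{A}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\sP{\mathsf{P}}
\def\sR{\mathsf{R}}
\def\cA{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\fo{\mathfrak{o}}
\def\fc{\mathfrak{c}}
\def\wt{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The Existence of Cuspidal Theta Representations on Covers of Split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedberg and Ginzburg showed that the $r$-fold metaplectic cover of $GL_n$ can carry a cuspidal theta
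representation only if $n$ divides $r$. We give a necessary and sufficient condition for every
Brylinski--Deligne cover of every split group with simply connected derived group, over any number field.
In type $A$ the answer is the divisibility condition. There are also cuspidal theta representations in types
$B$, $C$, $D$, $E_6$ and $E_7$, in at most three degrees for each group. They owe their cuspidality to the
complex places.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{intro}

Fix an integer $r\ge1$, a number field $F$ which contains the group $\mu_r$ of all $r$-th roots of unity, and a
faithful character $\epsilon$ of $\mu_r$. Write $\A$ for the adele ring of $F$. Let $G$ be a split connected
reductive group over $F$, with split maximal torus $T$. By Brylinski and Deligne \cite{B-D}, a central extension
of $G$ by $K_2$ gives an $r$-fold cover $\wt G(\A)$ which splits over $G(F)$, and a Weyl-invariant quadratic form
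$Q$ on the cocharacters of $T$. All representations will be genuine, meaning that $\mu_r$ acts by $\epsilon$.
The root subgroups $x_\alpha$ lift canonically to the cover, and we put
$$w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(-1),\qquad
n_\alpha=\frac{r}{\gcd(r,Q(\alpha^\vee))}.$$

Let $v$ be a finite place at which the cover is unramified. The principal series of $\wt G(F_v)$ are parametrized
by the genuine characters $\xi$ of the center of $\wt T(F_v)$. Suppose that $\xi$ is unramified and that
$\xi(h_\alpha(x^{n_\alpha}))=|x|_v$ for every simple root $\alpha$. Then the unramified constituent of the
principal series is called a local theta representation. This notion is due to Kazhdan and Patterson
\cite{K-P1} for $GL_n$; see Gao \cite{Ga1} for other groups. As in Friedberg and Ginzburg \cite{F-G1}, we make
the following definition.

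\begin{definition}\label{def1}
A cuspidal theta representation of $\wt G(\A)$ is an irreducible cuspidal automorphic representation whose
component at almost every place is a local theta representation.
\end{definition}

The theta representations obtained from residues of Eisenstein series are not cuspidal. Cuspidal ones were found on
covers of $GL_2$ by Gelbart and Piatetski-Shapiro \cite{G-PS} and by Flicker \cite{F}, and on the three-fold cover
of $GL_3$ by Patterson and Piatetski-Shapiro \cite{P-PS}. For the $r$-fold cover of $GL_n$, the main theorem of
\cite{F-G1} gives necessary conditions. If there is a cuspidal theta representation attached to a Hecke
character $\chi$, then $n$ divides $r$, the number $n$ is determined by $r$ and $\chi$, and $\chi$ is not an
$r$-th power.

We consider the existence problem for all split groups. Let $G_{sc}$ be the simply connected cover of the derived
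group of $G$. By the \emph{degree} of the cover on a simple factor of $G_{sc}$ we mean the number $n_\alpha$,
where $\alpha$ is a long root of that factor. Our main result is

\begin{theorem}\label{th1}
If $\wt G(\A)$ has a cuspidal theta representation, then every simple factor of $G_{sc}$ appears, with its degree,
in the following table.
$$\begin{array}{l|l}
\text{type}&\text{degree}\\ \hline
A_{n-1}&\text{any multiple of } n\\
B_\ell,\ \ell\ge2&2\ell+2\\
C_\ell,\ \ell\ge2&4\ell-2\\
D_\ell,\ \ell\ge5\text{ odd}&2\ell-2\\
D_\ell,\ \ell\ge4\text{ even}&\ell,\ \ 2\ell-4,\ \ 2\ell-2\\
E_6&9,\ \ 12\\
E_7&14,\ \ 18
\end{array}$$
In particular $E_8$, $F_4$ and $G_2$ do not occur. If the derived group of $G$ is simply connected, then this
condition is also sufficient.
\end{theorem}

The smallest example outside type $A$ is the six-fold cover of $Sp_4$ over $\mathbb{Q}(\sqrt{-3})$. The covers in
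our list for type $C$ are those on which Friedberg and Ginzburg \cite{F-G2} obtained factorizable Whittaker
functions by descent, conditionally when $\ell>2$.

We deduce Theorem~\ref{th1} from a description of all square integrable theta representations. Let $G_0$ be split,
simply connected and almost simple, with $Q(\alpha^\vee)=1$ for long roots $\alpha$. Index the simple roots
$\alpha_i$, the fundamental weights $\omega_i$ and the fundamental coweights $\omega_i^\vee$ by
$\Delta=\{1,\dots,\ell\}$, and write $n_i=n_{\alpha_i}$. The action of the adjoint torus $T_{ad}$ lifts uniquely to
the extension of $G_0$. Put
$$G^+=G_0\rtimes T_{ad},\qquad \wt G^+=\wt G_0\rtimes T_{ad}.$$
Let $\eta=(\eta_1,\dots,\eta_\ell)$ be a tuple of Hecke characters, each trivial on the diagonal
$\mathbb{R}_{>0}$, and put $\rho=\sum\omega_i/n_i$. At almost every place let $\Theta(\eta_v)$ be the local theta
representation with $\xi(\omega_i^\vee(x^{n_i}))=\eta_{i,v}(x)|x|^{\langle\rho,n_i\omega_i^\vee\rangle}$. Let
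$\cA_\eta$ be the sum of all representations in the discrete spectrum whose component is $\Theta(\eta_v)$ for almost
all $v$. Throughout, the discrete spectrum is taken modulo the usual central subgroup
$Z^+\cong\mathbb{R}_{>0}^{\dim Z}$.

Let $\sP\supset\sR$ be the weight and root lattices of $G_0$. At any place $v$, the restriction of $\eta_{i,v}$ to
$\mu_{n_i}$ is a power $\epsilon^{k_i}$. Let $c_v(\eta)$ be the class of $\sum k_i\alpha_i/n_i$ modulo $\sR$. For
$J\subset\Delta$, with Weyl group $W_J$, define a subgroup $\Omega_v(J)$ of $\sP/\sR$ as the image of
$$\sP\cap\sum_{j\in J}\Z\frac{\alpha_j}{n_j}\quad(v\text{ finite}),\qquad\qquad
\sP\cap\{y\rho-\rho\ :\ y\in W_J\}\quad(v\text{ complex}).$$

\begin{theorem}\label{th2}
Suppose that $F$ is totally imaginary, as it must be if $r\ge3$.

(i)~If an irreducible representation in the discrete spectrum of $\wt G^+(\A)$ is a local theta representation at a
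single finite place prime to $r$, then it lies in some $\cA_\eta$.

(ii)~The space $\cA_\eta$ is nonzero if and only if $c_v(\eta)\in\Omega_v(\Delta)$ for all $v$. It is then
irreducible.

(iii)~A nonzero $\cA_\eta$ is cuspidal if and only if for every proper subset $J\subset\Delta$ there is a place
$v$ with $c_v(\eta)\notin\Omega_v(J)$.
\end{theorem}

The proof compares $\wt G$ with a linear group $H$, introduced in Section~\ref{groups}, on which theta
representations correspond to characters. In Section~\ref{stable} we attach an element of the cover to each
sufficiently regular element of $H$. In Section~\ref{orbital} we match orbital integrals at the unramified places,
using Ng\^o's theorem. In Section~\ref{limit} we insert high powers of an Iwahori--Hecke operator into the trace
formula. In the limit only theta representations survive on the spectral side, and only tori with the largest
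possible Galois group survive on the geometric side. We therefore need neither a stabilization nor a transfer at
the bad places. The resulting character identity gives the first two parts of Theorem~\ref{th2}; see
Section~\ref{unique}. The third part is proved in Section~\ref{residue}. In Section~\ref{degree} we compute the
groups $\Omega_v(J)$, treat fields with a real place, and explain how Theorem~\ref{th2} specializes to the
conditions of \cite{F-G1}.

Several ideas come from earlier work. Trace formulas for covers of $GL_n$ were compared with those of $GL_n$ by
Flicker \cite{F}, Kazhdan and Patterson \cite{K-P2}, Flicker and Kazhdan \cite{F-K1} and Mezo \cite{Me}. The view of
the theta character as a lift of the trivial character goes back to these papers, and for $GL_n(\mathbb{C})$ the
lift was computed by Tadi\'c \cite{Ta}. Test functions with very regular support at one place are used in
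\cite{F-K2}. A stable conjugacy calibrated by an isogeny of tori was introduced by Li \cite{Li2} for covers of
symplectic groups.

\section{The Groups $G$ and $H$}\label{groups}

We begin by reducing Theorem~\ref{th1} to the groups $G^+$.

\begin{lemma}\label{restrict}
If $\wt G(\A)$ has a cuspidal theta representation, then so does $\wt G_{sc}(\A)$. The converse holds if the
derived group of $G$ is simply connected.
\end{lemma}

\begin{proof}
Call cuspidal representations $\pi$ of $\wt G(\A)$ and $\pi_0$ of $\wt G_{sc}(\A)$ linked if the pull-back of some
form in $\pi$ is not orthogonal to $\pi_0$. Then $\pi_{0,v}$ is a quotient of the pull-back of $\pi_v$, and the same
holds for their Jacquet modules. The elements $h_\alpha(x^{n_\alpha})$ are central in both covering tori. Hence
$\pi$ is a theta representation if and only if $\pi_0$ is. Every $\pi$ is linked to some $\pi_0$, since cusp forms
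pull back to rapidly decreasing cuspidal functions.

For the converse write $G=G_{sc}\rtimes T_1$ with $T_1\subset T$, and let $\varphi_0\neq0$ lie in $\pi_0$. Take a smooth
genuine function $\psi$ on $\wt T_1(\A)^1$ with small support and $\psi(1)=1$. Put $\Psi(gt)=\varphi_0(g)\psi(t)$
and $\varphi(x)=\sum_{t\in T_1(F)}\Psi(tx)$. Then $\varphi$ is a cuspidal function on $G(F)\backslash\wt G(\A)^1$,
rapidly decreasing with all its derivatives, which restricts to $\varphi_0$. Its expansion in cuspidal
representations converges uniformly, so one of them is linked to $\pi_0$.
\end{proof}

Extensions of $G_{sc}$ are classified by $Q$ (\cite{B-D}, Theorem 4.7). So a cuspidal representation of
$\wt G_{sc}(\A)$ is a tensor product over the simple factors. On each factor we may take $Q(\alpha^\vee)=1$ for long
roots, after replacing $r$ by the degree and changing $\epsilon$. By Lemma~\ref{restrict} it is enough to prove
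Theorem~\ref{th1} for $G^+$.

{\sl From now until the end of Section~\ref{residue}, $F$ is totally imaginary and $G$ is the standard Levi
subgroup of $G^+$ attached to some $J\subset\Delta$.} Let $W=W_J$, and let $U$ be the standard maximal unipotent
subgroup of $G$. The cocharacter and character lattices of $T$ are $Y=\sR^\vee\oplus\sP^\vee$ and
$X=\sP\oplus\sR$, and a root $\alpha$ is the element $(\alpha,\alpha)$ of $X$. The bilinear form $B$ of $Q$
vanishes on $\sP^\vee\times\sP^\vee$ and satisfies $B(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$. Hence
$$Y_H=\{y\in Y\ :\ B(y,Y)\subset r\Z\}$$
has the basis $n_i\alpha_i^\vee$, $n_i\omega_i^\vee$ $(i\in\Delta)$. The dual lattice $X_H\supset X$ has the dual
basis $\mathcal B$, consisting of $\beta_i=(\omega_i/n_i,0)$ and $\beta_i'=(0,\alpha_i/n_i)$. The map
$b=B/r:Y\to X_H$ is injective and $W$-equivariant, and
\begin{equation}\label{basis}
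b(0,\omega_i^\vee)=m_i\beta_i,\qquad b(\alpha_i^\vee,-\alpha_i^\vee)=m_i\beta_i',
\end{equation}
where $m_i=n_iQ(\alpha_i^\vee)/r$ is prime to $n_i$.

Let $H$ be the split group with cocharacter lattice $Y_H$, roots $\alpha_H=\alpha/n_\alpha$ and coroots
$\alpha_H^\vee=n_\alpha\alpha^\vee$. Its dual is the usual dual group of the cover \cite{We}. We now write
$\rho=\rho_G$ for half the sum of the positive roots of $H$. Both $G$ and $H$ have connected center and simply
connected derived group. In fact $H$ is a group of the same kind as $G$, so all that we prove for $\wt G$ applies
to $H$ with $r=1$.

Let $\iota:T_H\to T$ be the natural isogeny. Its kernel $A$ is a constant group; put $A_G=A^W=A\cap Z(H)$. The basis
$\mathcal B$ shows that
\begin{equation}\label{index}
\#A_G=[X(H):X(G)].
\end{equation}
Every maximal torus $C$ of $G$ is a twist of $T$ by a cocycle in $W$. So it comes with an isogeny
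$\iota:C_H\to C$, where $C_H$ is a maximal torus of $H$ defined up to stable conjugacy.

Let $k$ be $F$ or one of its completions, and let $\wt G(k)$ be the extension of $G(k)$ by $K_2(k)/r$. There is a
homomorphism $d\mapsto d^*$ from $T_H(k)$ to the center of $\wt T(k)$, lifting $\iota$, given by
$$(n_i\alpha_i^\vee)(x)\mapsto h_{\alpha_i}(x^{n_i}),\qquad (n_i\omega_i^\vee)(x)\mapsto\omega_i^\vee(x^{n_i}).$$
It is trivial on $A$. It is $W$-equivariant, by the relation
$w_\alpha(1)\wt t\,w_\alpha(1)^{-1}=\wt t\,h_\alpha(\alpha(t)^{-1})$.

Put $D=H/H_{der}$. From now on $\eta$ denotes a character of $D(\A)$ trivial on $D(F)Z^+$. We define
$\Theta(\eta_v)$ by $\xi(d^*)=\eta_v(d)|\rho(d)|$, and $\cA_\eta=\cA^G_\eta$ as before. For $G=G^+$ this agrees with
Section~\ref{intro}.

\section{Stable Conjugacy in the Cover}\label{stable}

For a $k$-torus $C$, let $C^\vee$ be the $k$-torus whose cocharacter lattice is $X(C)$. We use the following facts
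from \cite{B-D}, Sections 3 and 7. Central extensions of $C$ by $K_2$ satisfy Galois descent. Over $\bar k$ the
automorphism group of such an extension is $\Hom(C,K_2)=C^\vee(\bar k)$, and conjugation by $t\in C(\bar k)$ is the
automorphism $B(t)$. For a Galois cocycle $t$ with values in $C$, let $E(t)$ denote the twist by $t$ of the trivial
extension of $C^\vee$. This is a commutative extension of $C^\vee$ by $K_2$.

Let $C\subset G$ be a maximal torus, and let $g\in G(\bar k)$ be such that $t_\sigma=g^{-1}\sigma(g)$ lies in $C$
for all $\sigma$. Put $C'=gCg^{-1}$. Conjugation by $g$ identifies $\wt{C'}$ with the Baer sum $\wt C+E(Bt)$. Since
$B=rb$, the pull-back $\iota^*E(Bt)$ is $r$ times the extension $E(bt)$ of $C_H$, and so it is canonically split
modulo $r$. Write $\iota^*\wt C(k)$ for the group of pairs $(\delta,\wt\gamma)$ with $\delta\in C_H(k)$ and
$\wt\gamma\in\wt G(k)$ above $\iota(\delta)$. We have obtained an isomorphism
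$$\tau_g:\iota^*\wt C(k)\longrightarrow\iota^*\wt{C'}(k),$$
which is continuous if $k$ is local. Replacing $g$ by $gc$ changes $E(Bt)$ and $E(bt)$ by the compatible isomorphisms
$B(c)$ and $b(c)$. So $\tau_g$ depends only on $gC$. These maps are transitive and compatible with localization,
and $\tau_g$ is ordinary conjugation if $g\in G(k)$.

To compute $\tau_g$ we use a pairing. Let $C$ be any $k$-torus, $t\in H^1(k,C)$, and
$\kappa\in C^\vee(k)[r]=\Hom_{\mathrm{Gal}}(Y(C),\mu_r)$. Lift $\kappa$ to $\wt\kappa\in E(t)(k)$ and put
$\langle t,\kappa\rangle=\wt\kappa^{\,r}\in K_2(k)/r$. This is bimultiplicative and functorial in $C$.

\begin{lemma}\label{TN}
Let $k$ be $p$-adic. For each $C$, the pairing $\langle t,\kappa\rangle$ is the Tate--Nakayama pairing followed by
an automorphism of $\mu_r$.
\end{lemma}

\begin{proof}
Let $k_1$ be a Galois splitting field of $C$ whose degree is divisible by $r$. By Tate--Nakayama, $t$ is represented
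by an element $y\in Y(C)$ of norm zero. Thus $t$ is the image of the fundamental class $t_1$ under the map
$(\Res_{k_1/k}\Gm)/\Gm\to C$ defined by $y$. The dual map sends $\kappa$ to the element $\kappa(y)\in\mu_r$ of the
norm one torus of $k_1$. So it is enough to show that $\zeta\mapsto\langle t_1,\zeta\rangle$ is an automorphism of
$\mu_r$.

Let $k_0$ be the unramified extension of the same degree, with fundamental class $t_0$. Both $t_0$ and $t_1$ come
from one class for the torus $(\Res_{k_1/k}\Gm\times\Res_{k_0/k}\Gm)/\Gm$. In the dual torus, $(\zeta,1)$ and
$(1,\zeta)$ differ by an element of the split subtorus $\{(z,z^{-1})\}$. The pairing is trivial there by Hilbert's
Theorem 90. Hence $\langle t_1,\zeta\rangle=\langle t_0,\zeta\rangle$.

The norm one torus of $k_0$ is the quotient of $\Res_{k_0/k}\Gm$ by $\Gm$ under $u\mapsto\mathrm{Fr}(u)/u$. Push out
this extension by $\{\varpi,\cdot\}:\Gm\to K_2$, with $\varpi$ a uniformizer. The result splits over $\bar k$, so it
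is $E(t)$ for a multiple $t$ of $t_0$. If $\zeta=\mathrm{Fr}(u)/u$ has order $r$, then $k(u)$ is unramified of
degree $r$. So $\langle t,\zeta\rangle$, which is the Hilbert symbol $(\varpi,u^r)$, has order $r$.
\end{proof}

\begin{lemma}\label{central}
Let $L\supset C$ be a connected reductive subgroup of $G$, and let $\delta\in C_H(k)$ be such that
$\gamma=\iota(\delta)$ is central in $L$. Suppose that $g\in L_{sc}(\bar k)$ has its cocycle $t$ in the preimage
$C_{sc}$ of $C$. Define $\kappa_\delta(y)=b(y)(\delta)$ for $y\in Y(C_{sc})$. Then
$$\tau_g(\delta,\wt\gamma)=(g\delta g^{-1},\langle t,\kappa_\delta\rangle\wt\gamma).$$
For a root $\alpha$ of $L$, we have $\kappa_\delta(\alpha^\vee)=1$ if and only if $\alpha_H(\delta)=1$.
\end{lemma}

\begin{proof}
The extension $E(Bt)$ is the pull-back of $E(t)$ under $B:C\to C_{sc}^\vee$, and this map kills $\gamma$. So the
fiber of $E(Bt)$ at $\gamma$ has a base point, and the splitting that defines $\tau_g$ differs from it by
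$\wt\kappa_\delta^{\,r}$. The base point identifies the fibers of $\wt C$ and $\wt{C'}$ at $\gamma$. We must show that
this identification is the identity of the fiber of $\wt G$. This is an equality in $K_2(k)$.

By Suslin \cite{Su}, Theorem 3.6, $K_2(k)$ injects into $K_2(k')$ when $k$ is algebraically closed in $k'$. Take for
$k'$ the function field of the torsor $gC_{sc}$. Over $k'$ we may choose $g$ rational, and the identification is
conjugation by $g$. This fixes $\wt\gamma$, since the commutator with $\gamma$ is a homomorphism $L_{sc}\to K_2$ and
every such homomorphism is trivial.

Finally, $\alpha_H(\delta)\in\mu_{n_\alpha}$, and $\kappa_\delta(\alpha^\vee)$ is its power with exponent
$n_\alpha Q(\alpha^\vee)/r$. This exponent is prime to $n_\alpha$.
\end{proof}

Next we choose base points. Let $\Sigma\subset\wt G(k)$ be the set of elements
$$u\,d^*\prod_{i\in J}w_{\alpha_i}(a_i)\,u',\qquad u,u'\in U(k),\quad d\in T_H(k),\quad a_i\in k^\times,$$
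with the product taken in any order. By Steinberg \cite{St}, for fixed $t\in T$ the elements
$t\prod x_{\alpha_i}(b_i)w_{\alpha_i}(1)$ are regular, and they map isomorphically onto a fiber of
$T/W\to G/G_{der}$. We refer to the image of an element in $T/W$ as its invariants.

\begin{lemma}\label{sigma}
Two elements of $\Sigma$ with the same invariants are conjugate under $G(k)$.
\end{lemma}

\begin{proof}
By \cite{St}, 8.9, proved in \cite{H-L}, an element of $\Sigma$ is $U(k)$-conjugate to one of the form
$d^*\prod x_{\alpha_i}(b_i)w_{\alpha_i}(a_i)$. We may permute the factors cyclically, and exchange neighboring
factors with orthogonal roots. Since the Dynkin diagram is a forest, we can reach any fixed order, say
$1,2,\dots$.

The coroots $s_1\cdots s_{i-1}\alpha_{i,H}^\vee$ form a basis of the coroot lattice of $H$, and
$h_{\alpha_i}(x^{n_i})w_{\alpha_i}(a)=w_{\alpha_i}(x^{n_i}a)$. Using the equivariance of $d\mapsto d^*$, we may
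therefore absorb any element of $(T_H\cap H_{der})(k)$ into the $a_i$. So we may assume that $d$ lies in the
subtorus spanned by the basis vectors of $Y_H$ other than $n_i\alpha_i^\vee$, $i\in J$. The center of $G$ is
connected, so after conjugating by $T(k)$ all $a_i$ are $1$. Now the invariants determine $\iota(d)$, hence $d^*$,
and also the $b_i$.
\end{proof}

Let $\delta\in C_H(k)$ be such that $\gamma=\iota(\delta)$ is regular. Take $d\in T_H(k)$ with the same image in $D$
as $\delta$. Steinberg's theorem gives $\wt\gamma_0\in\Sigma$ with the invariants of $\gamma$. Write
$\gamma=g\gamma_0g^{-1}$ with $g\in G(\bar k)$, and define the lift $\delta^*\in\wt G(k)$ of $\gamma$ by
$$(\delta,\delta^*)=\tau_g(g^{-1}\delta g,\wt\gamma_0).$$
By Lemma~\ref{sigma} this is independent of all choices.

\begin{proposition}\label{lift}
(i)~The map $\delta\mapsto\delta^*$ commutes with the maps $\tau_g$ and with localization. It is continuous if $k$
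is local.

(ii)~For $z\in Z(H)(k)$ we have $(z\delta)^*=z^*\delta^*$.

(iii)~If $C$ lies in a standard Levi subgroup $M$, then $\delta^*$ is the same for $M$ as for $G$. In particular,
for $C=T$ it is given by the homomorphism of Section~\ref{groups}.
\end{proposition}

\begin{proof}
Part (i) follows from the construction, because $\wt\gamma_0$ may be chosen continuously in $\delta$. For (ii), note
that $z^*\Sigma=\Sigma$, and that $\tau_g$ fixes $(z,z^*)$ by Lemma~\ref{central}. For (iii), let $\wt\gamma_0$ lie in
the set $\Sigma$ for $M$. Being regular in $G$, it is conjugate to $\wt\gamma_0\prod_jx_{-\alpha_j}(1)$, where
$\alpha_j$ runs over the simple roots outside $M$. This element lies in the set $\Sigma$ for $G$, since
$x_{-\alpha}(1)=x_\alpha(1)w_\alpha(-1)x_\alpha(1)$.
\end{proof}

\section{Orbital Integrals}\label{orbital}

Test functions on covers are anti-genuine. We regard them as measures, so that an orbital integral $O_{\wt\gamma}(f)$
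depends only on a measure on the torus. An invariant form of top degree on $T$ gives a measure on every $C(F_v)$,
since $W$ preserves it up to sign. We pull this form back to $C_H$ by $\iota$. In global arguments the archimedean
places are taken together, and modulo $Z^+$.

Let $D_G$ and $D_H$ be the Weyl discriminants, and let $\fc=T_H/W$, the product of $D$ and an affine space. For
$\delta\in\fc(F_v)$ with $\iota(\delta)$ regular, put
$$\cO(\delta,f)=|D_G(\iota\delta)|^{1/2}\sum_{g}O_{(g\delta g^{-1})^*}(f),$$
where $g$ runs over representatives of $H^1(F_v,C)$. This function is bounded, by Harish-Chandra's theorem. It has
relatively compact support and is continuous where it is defined. Its analogue $\cO^H(\delta,f^H)$ for $H$ is the
density of the push-forward of $f^H$ to $\fc(F_v)$, with respect to a Haar measure $d\delta$. For a unitary character
$\eta_v$ of $D(F_v)$ define
$$\chi_{\eta_v}(f)=|\#A|_v^{-1/2}\int_{\fc(F_v)}\eta_v(\delta)\,\cO(\delta,f)\,d\delta.$$
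By the Weyl integration formula, this distribution is the locally integrable function
\begin{equation}\label{char}
\chi_{\eta_v}(\wt\gamma)=|\#A|_v^{-1/2}\sum_{\substack{\delta\in C_H(F_v)\\ \iota(\delta)=\gamma}}
\epsilon(\wt\gamma/\delta^*)\,\eta_v(\delta)\,\Big|\frac{D_H(\delta)}{D_G(\gamma)}\Big|^{1/2},
\end{equation}
where $C$ is the centralizer of $\gamma$.

For the rest of this section $v$ is finite and prime to $r$. Let $k=F_v$, with integers $\fo$, uniformizer $\varpi$ and
residue field of order $q$. The cover splits over $K=G(\fo)$. Let $1_K$ be the unit of the spherical Hecke algebra.

We use the two main theorems of Ng\^o \cite{N}, which hold in characteristic zero for large residue characteristic
by \cite{C-H-L}. They concern orbital integrals of the characteristic function of $\mathfrak l(\fo)$, for an unramified
group $L$, normalized by $|D_L|^{1/2}$. The first says that the $\kappa$-orbital integral based at the Kostant section
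equals the stable orbital integral for the corresponding unramified endoscopic group. The second says that two
unramified groups with isogenous root data have the same stable orbital integrals. Here an isogeny need only
preserve the lines spanned by the roots and coroots.

\begin{proposition}\label{FL}
For almost all $v$ we have $\cO(\delta,1_K)=\cO^H(\delta,1_{H(\fo)})$ for all $\delta$.
\end{proposition}

\begin{proof}
Both sides vanish unless $\delta$ is compact. In that case choose $\wt\gamma_0\in\Sigma$ with integral coordinates.
It lies in the splitting of $K$ and its reduction is regular. We may assume that $C$ is its centralizer and that
$\delta^*=\wt\gamma_0$. We also embed $C_H$ in $H$ so that $\delta\in H(\fo)$. Let $\delta=\delta_s\delta_u$ and
$\gamma_0=\gamma_s\gamma_u$ be the topological Jordan decompositions. The centralizers $L$ of $\gamma_s$ and $L'$ of
$\delta_s$ are connected and unramified.

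An element of $K$ which is stably conjugate to $\gamma_s$ is $K$-conjugate to it (\cite{Ko}, Proposition 7.1). So
$\cO(\delta,1_K)$ is an integral over the stable conjugates $g\gamma_ug^{-1}\in L(\fo)$, with $g\in L_{sc}(\bar k)$.
The continuous homomorphism $\tau_g$ preserves topologically unipotent lifts. By Lemma~\ref{central} the integrand is
therefore $\epsilon(\langle t,\kappa_{\delta_s}\rangle)^{-1}$. Replace $L$ by the isogenous group
$L_{sc}\times Z(L)^\circ$ and take logarithms. By Lemma~\ref{TN}, $\cO(\delta,1_K)$ is the normalized
$\kappa$-orbital integral at $\log\gamma_u$, where $\kappa$ is a power of $\epsilon\circ\kappa_{\delta_s}$ with exponent
prime to $r$. The base point $\log\gamma_u$ is regular modulo $\varpi$, so it is conjugate under $L_{ad}(\fo)$ to a
point of the Kostant section. In the same way, $\cO^H(\delta,1_{H(\fo)})$ is the normalized stable orbital integral
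for $L'$ at $\log\delta_u$.

By the last assertion of Lemma~\ref{central}, the roots of the endoscopic group defined by $(C,\kappa)$ are the
$\alpha$ for which $\alpha_H$ is a root of $L'$. Inertia acts on $C$ through the Weyl group of $L'$. So the endoscopic
datum is unramified, and its root datum is isogenous to that of $L'$. Ng\^o's two theorems give the equality. Only
finitely many root data occur, so the bound on the residue characteristic is uniform.
\end{proof}

Let $I\subset K$ be the standard Iwahori subgroup, and let $\lambda\in Y_H$ be dominant. Let $e_\lambda$ be the
$I$-bi-invariant test function supported on $\mu_rI\lambda(\varpi)^*I$ which acts on $\pi^I\cong(\pi_U)^{T(\fo)}$ as
$q^{-\langle\rho,\lambda\rangle}\lambda(\varpi)^*$. Here and below Jacquet modules are normalized. Thus
$e_{\lambda+\lambda'}=e_\lambda e_{\lambda'}$, and the analogue $e^H_\lambda$ is a probability measure.

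Suppose that $\lambda$ is strictly dominant. Every element of $I\lambda(\varpi)I$ is then $I$-conjugate to some
$\gamma\in\lambda(\varpi)T(\fo)$, and $x^{-1}\gamma x$ lies in the double coset only for $x\in T(k)I$. With
Proposition~\ref{lift}(iii) this gives
\begin{equation}\label{iwahori}
\cO(\delta,e_\lambda)=\cO^H(\delta,e_\lambda^H)=q^{-\langle\rho,\lambda\rangle}/\vol T(\fo)
\qquad\text{for }\delta\in\lambda(\varpi)T_H(\fo).
\end{equation}
Both functions vanish on all other classes. The same number bounds the normalized orbital integrals of
$|e_\lambda|$.

\begin{lemma}\label{hecke}
Let $\lambda$ be a strictly dominant element of the coroot lattice of $H$, let $\lambda'\in Y_H$ be dominant, and
let $\pi$ be irreducible and unitary.

(i)~We have $\|\pi(e_{\lambda'})\|\le1$. If $\pi=\Theta(\eta_v)$, then $\pi^I$ is a line on which $e_{\lambda'}$ acts
by $\eta_v(\lambda'(\varpi))$. If $\pi$ is not of this form, then $\pi(e_{N\lambda})\to0$ as $N\to\infty$.

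(ii)~There is $c<1$ such that $\|\pi(e_{N\lambda})\|\ll c^N$, uniformly for all summands $\pi$ of representations
unitarily induced from proper parabolic subgroups.
\end{lemma}

\begin{proof}
The Iwahori--Hecke algebras of $\wt G$ and $H$ have the same Bernstein presentation \cite{Sa,G-G-K}. So there is an
isomorphism which matches the generators $\mathsf T_s$ for the simple reflections of $W$, and sends $e_{\lambda'}$ to
$e^H_{\lambda'}$. In both algebras these $\mathsf T_s$ are self-adjoint, and the adjoint of $e_{\lambda'}$ is the
conjugate of $e_{-w_0\lambda'}$ by $\mathsf T_{w_0}$. Hence the isomorphism preserves adjoints.

Now $e^H_{\lambda'}$ is the product of a unitary element and of elements $\mathsf T_s/q$, with $s$ an affine simple
reflection. The latter are self-adjoint with eigenvalues $1$ and $-1/q$. This gives the bound. Every $s$ occurs in
$e^H_\lambda$. So if $\|\pi(e_\lambda)\|=1$, some vector of $\pi^I$ is fixed by all $\mathsf T_s/q$. Such vectors form a
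submodule, and therefore $\pi^I$ is the module of an unramified character $\eta_v$ of $H(k)$. This means that
$\pi=\Theta(\eta_v)$, which proves (i).

Suppose that $\pi$ occurs in a representation induced from $M$. By the geometric lemma and the bound in (i) for $M$,
each eigenvalue of $e_\lambda$ has absolute value at most $q^{\langle x\rho_M-\rho,\lambda\rangle}$, for some $x\in W$
that keeps the positive roots of $M$ positive. These numbers are less than $1$. Since $\pi(e_\lambda)$ is a
contraction on a space of dimension at most $\#W$, part (ii) follows by putting it in triangular form.
\end{proof}

\section{A Limit of the Trace Formula}\label{limit}

Fix a finite place $w$ prime to $r$, with residue field of order $q$. Let $S\not\ni w$ be a finite set containing the
archimedean places, the divisors of $r$, and the places other than $w$ excluded in Proposition~\ref{FL}. Fix $\lambda$
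as in Lemma~\ref{hecke}, such that no Weyl conjugate of $\lambda$ is orthogonal to a fundamental weight of $G_{der}$.
Let $f_S$ be any test function at $S$. Let $f_N$ be the product of $f_S$, of $e_{N\lambda}$ at $w$, and of the units
elsewhere. Put
$$V=q^{N\langle\rho,\lambda\rangle},\qquad
\mathcal J(N)=\sum_\gamma\vol\big(C(F)Z^+\backslash C(\A)\big)\,O_\gamma(f_N),$$
where $\gamma$ runs over the regular elliptic classes of $G(F)$ and $C$ is the centralizer of $\gamma$. Let $\cA$ be the
sum of the representations in the discrete spectrum which are local theta representations at $w$.

\begin{proposition}\label{spectral}
As $N\to\infty$, $\mathcal J(N)$ tends to $\tr(f_S\mid\cA^{K^S})$.
\end{proposition}

\begin{proof}
We use the coarse trace formula $J^{\mathcal T}$ for covers. It is a polynomial in the truncation parameter
$\mathcal T$. Let $R$ be the regular representation and $\Lambda^{\mathcal T}$ the truncation projection. If $f$ is
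supported where $\log\|x\|\le a$, then $J^{\mathcal T}(f)=\tr\Lambda^{\mathcal T}R(f)\Lambda^{\mathcal T}$ as soon as all
simple roots exceed $C_0(1+a)$ on $\mathcal T$. See \cite{Li1}, Part I and Part III, Section 4, which follow Arthur
\cite{Ar}, Proposition 2.2.

Suppose that the kernel attached to a proper parabolic subgroup $P$ is nonzero on the diagonal. Then some semisimple
element of $P(F)$ has the invariants of an element in the support of $f_N$. Apply the product formula to its
determinant on the nilradical of a maximal parabolic subgroup containing $P$. The logarithm of the factor at $w$ is a
nonzero multiple of $N$, by the choice of $\lambda$, and the other factors are bounded. So $N$ is bounded. Also, every
element in the support is regular semisimple at $w$. Hence $J^{\mathcal T}(f_N)=\mathcal J(N)$ for large $N$.

By the Dixmier--Malliavin theorem we may assume that $f_N=f'*e_{N\lambda}*f''^{\,*}$, with $f'$ and $f''$ fixed. Take
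$\mathcal T$ to grow linearly with $N$. Then
$$\mathcal J(N)=\big\langle\Lambda^{\mathcal T}R(f')R(e_{N\lambda}),\ \Lambda^{\mathcal T}R(f'')\big\rangle_{HS}.$$
The number $\|\Lambda^{\mathcal T}R(f')\|_{HS}^2=J^{\mathcal T}(f'*f'^{\,*})$ grows polynomially in $N$, and likewise for
$f''$. By Lemma~\ref{hecke}(ii), the part of this inner product coming from the continuous spectrum tends to zero.

On the discrete spectrum $R(f')$ and $R(f'')$ are of trace class. Indeed the cover splits at infinity, so at a fixed
level we have finitely many arithmetic quotients of a linear group, and the theorem of Ji \cite{Ji} and M\"uller
\cite{Mu} applies. Now $\Lambda^{\mathcal T}\to1$ strongly, and by Lemma~\ref{hecke}(i) the operator $R(e_{N\lambda})$
tends strongly to the projection onto $\cA^{K_w}$. The Proposition follows.
\end{proof}

Call a regular stable class \emph{generic} if the Galois group acts on $X(C)$ through all of $W$.

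\begin{proposition}\label{count}
The classes which are not generic contribute $O(V^{-c})$ to $\mathcal J(N)$, for some $c>0$. Every generic class that
contributes is of the form $\iota(\delta)$ with $\delta\in C_H(F)$.
\end{proposition}

\begin{proof}
We first show that one stable class contributes $O(V^{-1+\varepsilon})$. Let $L^*(1,C)$ be the leading coefficient at
$s=1$ of the Artin $L$-function of $X(C)$. By Ono's formula for Tamagawa numbers, the contribution is at most a constant
times
\begin{equation}\label{crude}
L^*(1,C)\prod_vL_v(1,C)^{-1}|D_G(\gamma)|_v^{1/2}SO_\gamma(|f_{N,v}|),
\end{equation}
where $SO$ is the stable orbital integral on $G$, and $L_v=1$ at infinity. The factor at $w$ is $O(V^{-1})$, and the
factors at $S$ are bounded. At any other place the factor is $1$ unless $v$ divides $D_G(\gamma)$.

These remaining factors are bounded uniformly in $v$ and $\gamma$. Indeed, the map $G\to T/W$ is flat, and its fibers
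have rational singularities \cite{St,He}. For such a map, the number of points in a fiber modulo $p^j$, divided by
$p^{j\cdot(\text{relative dimension})}$, is uniformly bounded for large $p$ (\cite{C-G-H}, Theorem A). We apply this
after restriction of scalars to $\mathbb{Q}$. Now $D_G(\gamma)$ has height $V^{O(1)}$, so the product of these factors
is $O(V^\varepsilon)$. The splitting field of $C$ has discriminant $V^{O(1)}$. So $L^*(1,C)\ll V^\varepsilon$, by Artin
induction and the Brauer--Siegel theorem.

It remains to count the classes $\gamma$ with $O_\gamma(f_N)\ne0$. Embed $\bar F$ in $\mathbb{C}_p$ over $w$. Choose
$\delta\in T_H(\bar F)$ of valuation $-N\lambda$ such that $\iota(\delta)^{-1}$ is conjugate to $\gamma$. The group
$A\rtimes W$ acts on $T_H$ over $F$ with quotient $T/W$, and it acts freely on the orbit of $\delta$. So the Galois
conjugates of $\delta$ form an orbit of a subgroup $\Gamma$. We may fix $\Gamma$. Let $\bar\Gamma$ be its image in $W$.

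At each finite place $\wt\gamma$ commutes with $\wt C(F_v)$, since its orbital integral is not zero. If $y$ is a
cocharacter of $C$ defined over $F_v$, then the commutator of $y(u)$ with $\gamma$ is the Hilbert symbol of $u$ and
$B(y)(\gamma)$. Hence $b(y)(\delta)^r$ is an $r$-th power in $F_v$. By Chebotarev's theorem, $b(y)(a)=1$ whenever
$(a,x)\in\Gamma$ and $xy=y$. By \eqref{basis} this gives
\begin{equation}\label{good}
\beta(a)=1\qquad\text{whenever }(a,x)\in\Gamma,\ \ \beta\in W\mathcal B,\ \ x\beta=\beta.
\end{equation}
In particular $\Gamma\cong\bar\Gamma$, and the image of $\delta$ in $D$ is rational. By the product formula this image
lies in a finite set independent of $N$. Fix it, and let $\mathcal V$ be the fiber of $T_H\to D$ over it.

Suppose that $\bar\Gamma=W$. The reflection $s_i$ fixes every element of $\mathcal B$ except $\beta_i$. So by
\eqref{good} its lift to $\Gamma$ is $(\alpha_{i,H}^\vee(\zeta_i),s_i)$, with $\zeta_i\in\mu_{n_i}$. This is the
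conjugate of $s_i$ by the element $\prod_j(n_j\omega_j^\vee)(\zeta_j)$ of $A$. After translating $\delta$ by an element
of $A$ we have $\Gamma=W$. This proves the second assertion.

Now suppose that $\bar\Gamma\ne W$. We show that there are $O(V^{1-c})$ possibilities for $\delta$. For
$\beta\in W\mathcal B$, let $p_\beta$ be the sum of the distinct $\Gamma$-translates of the function $\beta$. By
\eqref{good}, $p_\beta$ contains each character in $\bar\Gamma\beta$ exactly once, with a root of unity as coefficient.
The value $p_\beta(\delta)$ lies in $F$, is bounded at $S$, and is integral outside $S\cup\{w\}$.

For $x\in W$, let $\mathcal V_x$ be the set of points of $\mathcal V(\mathbb{C}_p)$ of valuation $-Nx\lambda$. We use the
following consequence of Hensel's lemma. Suppose that each of $\#J$ Laurent polynomials has a unique largest monomial on
$\mathcal V_x$, and that these monomials are coordinates on $\mathcal V$. Then the polynomials map $\mathcal V_x$
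bijectively onto a product of circles.

Assume first that $s_j\beta_j\notin\bar\Gamma\beta_j$ for some $j\in J$. Every element of $W\beta_j$ other than $\beta_j$
is at most $s_j\beta_j=\beta_j-\alpha_{j,H}$ in the dominance order. So for each $i\in J$ the largest monomial of
$p_{s_j\beta_i}$ on $\mathcal V_1$ is $s_j\beta_i$. Therefore $\delta$ is determined by the values of these polynomials.
The $i$-th value has absolute value $q^{N\langle s_j\beta_i,\lambda\rangle}$ at $w$, so it has
$O(1+q^{N\langle s_j\beta_i,\lambda\rangle})$ possibilities. The numbers $\langle\beta_i,\lambda\rangle$, $i\in J$, are
positive with sum $\langle\rho,\lambda\rangle$. Hence the total is $O(V^{1-c})$.

Assume instead that $s_j\beta_j\in\bar\Gamma\beta_j$ for all $j\in J$, and choose $j$ with $s_j\notin\bar\Gamma$. Then
$\mathbf p=(p_{\beta_i})_{i\in J}$ maps both $\mathcal V_1$ and $\mathcal V_{s_j}$ bijectively onto the same product of
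circles, which is Zariski dense. No element of $\Gamma$ carries $\mathcal V_1$ to $\mathcal V_{s_j}$. So $\mathbf p$ has
degree at least two on the geometrically irreducible variety $\mathcal V/\Gamma$, and $\mathbf p(\delta)$ lies in a fixed
thin set. Such a set omits a positive proportion of the residue classes modulo each prime in a set of positive density
(\cite{Se}, Chapter 13). This property survives rescaling and translating the coordinates. After rescaling, the points
$\mathbf p(\delta)$ are integral points in a box of volume $O(V)$, all of whose sides exceed a positive power of $V$. Cut
the box into cubes and apply the large sieve (\cite{Se}, Chapter 12). This gives $O(V^{1-c})$ points, and
$\mathbf p(\delta)$ determines $\delta$.
\end{proof}

We can now prove the character identity, and with it the first part of Theorem~\ref{th2}.

\begin{proposition}\label{identity}
The space $\cA$ is contained in $\bigoplus_\eta\cA_\eta$. For each $\eta$, every sufficiently large $S$, and every
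$f_S=\otimes f_v$, we have
\begin{equation}\label{main}
\tr(f_S\mid\cA_\eta^{K^S})=\prod_{v\in S}\chi_{\eta_v}(f_v).
\end{equation}
\end{proposition}

\begin{proof}
Let $C$ be the centralizer of a generic class, with complex dual torus $\widehat C$. Then $\widehat C^{\,W}$ is the
center of the dual group, and is connected. A cocycle of $W$ in $\widehat C$ which is a coboundary on each
$\langle s_i\rangle$ has the form $s_i\mapsto\alpha_i(z_i)$. So it is the coboundary of any element on which the
$\alpha_i^\vee$ take the values $z_i$. By Tate--Nakayama duality, $H^1(F,C)\to\bigoplus_vH^1(F_v,C)$ is therefore
bijective, and $C$ has Tamagawa number one. The same holds for $C_H$.

Let $\gamma=\iota(\delta)$ with $\delta\in C_H(F)$. By Proposition~\ref{lift}(i) and the reciprocity law, the product of
the local lifts $\delta^*$ is the image of $\gamma$ under the splitting of $G(F)$. The same is true for every stable
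conjugate. So the stable class of $\gamma$ contributes
$$\vol\big(C(F)Z^+\backslash C(\A)\big)\,L^*(1,C)\prod_vL_v(1,C)^{-1}\cO(\delta,f_{N,v}).$$
There are $\#A_G$ choices of $\delta$. By \eqref{index}, the volume is $\#A_G$ times the corresponding volume for $C_H$,
when the same measure on $Z^+$ is used. Thus Propositions~\ref{FL} and \ref{count} and equation \eqref{iwahori} give
$$\mathcal J(N)=\nu_N\big(\cO(\cdot,f_S)\big)+o(1).$$
Here $\nu_N$ is a positive measure on $\fc(F_S)/Z^+$, supported on generic rational points, which depends only on $H$.

Apply the same formula and Proposition~\ref{spectral} to $H$. By strong approximation, an automorphic representation of
$H(\A)$ which is a character at $w$ is a character. Every smooth compactly supported $\Psi$ on $\fc(F_S)/Z^+$ is of the
form $\cO^H(\cdot,f_S^H)$, because $H\to\fc$ is a submersion along Steinberg's section. Hence
\begin{equation}\label{equi}
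\lim_{N\to\infty}\nu_N(\Psi)=\sum_\eta\int\eta_S(\delta)\Psi(\delta)\,d\delta,
\end{equation}
where $\eta$ runs over the characters unramified outside $S$.

By Poisson summation, the limit measure is a sum of Haar measures on a discrete set of fibers of $\fc\to D$. The locus
$D_G(\iota\delta)=0$ has measure zero in each fiber. Since the $\nu_N$ are positive, they also converge to this measure
on the bounded function $\Psi=\cO(\cdot,f_S)$, which is continuous off that locus. By Proposition~\ref{lift}(ii) the
integral of this function along the fibers is smooth. So Poisson summation applies again, and \eqref{equi} holds for it.
With Proposition~\ref{spectral} and the product formula for $\#A$, we obtain
\begin{equation}\label{total}
\tr(f_S\mid\cA^{K^S})=\sum_\eta\prod_{v\in S}\chi_{\eta_v}(f_v).
\end{equation}
Both sides converge absolutely.

Enlarge $S$ by places $u_1,\dots,u_m$, use the test function $e_{\lambda_i+N\lambda}$ at $u_i$, and let $N\to\infty$. By
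\eqref{iwahori}, Lemma~\ref{hecke}(i) and dominated convergence,
$$\sum_\pi\tr\pi_S(f_S)\prod_i\eta_{\pi,u_i}(\lambda_i(\varpi))
=\sum_\eta\prod_{v\in S}\chi_{\eta_v}(f_v)\prod_i\eta_{u_i}(\lambda_i(\varpi)).$$
Here $\pi$ runs, with multiplicity, over the constituents of $\cA$ which are unramified outside $S$ and of the form
$\Theta(\eta_{\pi,u_i})$ at each $u_i$. Take all $\lambda_i=0$ and $f_S$ of positive type, and compare with
\eqref{total}. We find that the condition at the $u_i$ is automatic.

For general $\lambda_i\in Y_H$, the identity says that two finite measures have the same Fourier coefficients. They live on
the product, over $u\notin S\cup\{w\}$, of the compact groups of unramified unitary characters of $D(F_u)$. So they are
equal. This proves the first assertion. It also proves \eqref{main}, on choosing $w$ outside $S$.
\end{proof}

\section{The Uniqueness Property}\label{unique}

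In this section we analyze the local factors of \eqref{main} and prove the second part of Theorem~\ref{th2}. We identify
the character group of $A$ with $X_H/X$.

\begin{lemma}\label{complex}
Let $v$ be complex. If $\eta_v|_A$ is the class of $y\rho-\rho$ for some $y\in W$, then $\chi_{\eta_v}$ is an irreducible
character up to sign. Otherwise it is zero.
\end{lemma}

\begin{proof}
Write $\eta_v(\delta)=\delta^a\bar\delta^{a'}$, where $a$ and $a'$ are $W$-invariant and $a-a'\in X_H$. By Weyl's
denominator formula, $|D_H(\delta)|_v^{1/2}=\sum_{x,y}\sgn(xy)\delta^{x\rho}\bar\delta^{y\rho}$. Since
$|\#A|_v^{-1/2}=1/\#A$, formula \eqref{char} is an average over $A$. Therefore
\begin{equation}\label{ps}
\chi_{\eta_v}=\sum_y\sgn(y)\,I(\rho+a,\,y\rho+a'),
\end{equation}
where $I(\cdot,\cdot)$ is a principal series character, and the sum is over the $y$ with $y\rho-\rho\in a-a'+X$.

Suppose that the sum is not empty. The center of $G$ is connected, so the root lattice is saturated in $X$. Thus the
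weights $y\rho+a'$ that occur form one orbit of their integral Weyl group. They are regular, so the alternating sum of the
corresponding Verma modules is, up to sign, the simple module whose highest weight is the dominant one. The weight
$\rho+a$ is regular and dominant. The equivalence of Bernstein and Gelfand \cite{B-G} therefore turns this identity into
the assertion that \eqref{ps} is an irreducible character up to sign.
\end{proof}

At a finite place, with $k=F_v$, the elliptic norm of a genuine class function with a unitary central character is
$$\|\chi\|^2=\sum_C\frac1{\#W_C}\sum_{t\in H^1(k,C)}\ \avg_{\gamma\in C_t(k)}|D_G(\gamma)|\,|\chi(\wt\gamma)|^2.$$
Here $C$ runs over the stable classes of elliptic maximal tori, $W_C$ is the group of $k$-points of the Weyl group, $C_t$
is the stable conjugate given by $t$, and the average is taken modulo $\iota(Z(H)(k))$.

\begin{lemma}\label{finite}
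Let $v$ be finite. If $\eta_v$ is trivial on $A_G$, then $\|\chi_{\eta_v}\|=1$. Otherwise $\chi_{\eta_v}=0$.
\end{lemma}

\begin{proof}
For $a\in A_G$ we have $(a\delta)^*=\delta^*$, by Proposition~\ref{lift}(ii). This proves the second assertion. For the
first, let $A_C$ be the kernel of $C_H\to C$, and expand $|\chi_{\eta_v}|^2$ as a sum over pairs $(\delta,a\delta)$ with
$a\in A_C(k)$. Apply Lemma~\ref{central} to $a$, with $L=G$. It shows that passing from $C$ to $C_t$ multiplies
$(a\delta)^*/\delta^*$ by $\langle t,\kappa_a\rangle$. The torus $C_{sc}$ is anisotropic. So by Lemma~\ref{TN} this character
of $t$ is trivial only if $\kappa_a=1$, that is, only if $a\in A_G$. Hence
$$\|\chi_{\eta_v}\|^2=\sum_C\frac1{\#W_C}\cdot
\frac{\#H^1(k,C)\ \#A_G\ \#A_C(k)}{|\#A|_v\,[C(k):\iota C_H(k)]}\ \avg_{\delta\in C_H(k)}|D_H(\delta)|.$$

Consider the long exact sequence of $1\to A_C\to C_H\to C\to1$. By duality and \eqref{index}, the kernel of
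$H^2(k,C_H)\to H^2(k,C)$ has order $\#A_G$. By Tate's formula, the Euler characteristic of $A_C$ is $|\#A|_v$. It follows
that the second fraction equals $\#H^1(k,C_H)$. So the sum is the squared elliptic norm of the trivial character of $H(k)$.
This equals the squared norm of the Steinberg character, which is $1$.
\end{proof}

The next proof uses standard facts about $p$-adic groups which also hold for their finite central extensions. The character
of a Jacquet module is given by the character of the representation on contracting elements (Casselman's theorem; compare
\cite{F-K1}). Square integrability is detected by the exponents (Casselman's criterion \cite{B-J}). The Aubert involution
preserves irreducibility \cite{F-P}; it exchanges the exponents along opposite parabolic subgroups, and changes elliptic
characters only by a sign. Discrete series have pseudo-coefficients, and their elliptic characters are orthonormal
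(\cite{Li1}, Parts II and IV).

\begin{proposition}\label{irred}
The space $\cA_\eta$ is nonzero if and only if every $\chi_{\eta_v}$ is nonzero. It is then irreducible. At each finite
place, its central exponents along a standard parabolic subgroup with Levi subgroup $M$ have real part $\rho_M-\rho$.
\end{proposition}

\begin{proof}
The first assertion is clear from \eqref{main}. Suppose that $\cA_\eta^{K^S}\ne0$. Apply \eqref{main} to functions of positive
type. By Lemma~\ref{complex}, all constituents have the same infinitesimal character. By linear independence of characters,
$\cA_\eta^{K^S}=\pi_\infty\otimes\mathcal M$ with $\pi_\infty$ irreducible. Here $\mathcal M$ is an admissible unitary
representation at the finite places of $S$, whose character is $\pm\prod\chi_{\eta_v}$.

Fix one of these places and a standard parabolic subgroup $P$ with Levi subgroup $M$. On elements of $M$ which strictly
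contract the unipotent radical, the ratio $|D_G/D_M|$ is the inverse of the modular character, and similarly for $H$. By
\eqref{char}, Proposition~\ref{lift}(iii) and Casselman's theorem, the character of $\mathcal M_P$ on this open set is obtained
by replacing $\chi_{\eta_v}$ with $\chi^M_{\eta_v}\cdot|\rho_M-\rho|$. This is an identity of distributions.

Let $z$ be a strictly contracting central element of the corresponding Levi subgroup of $H$. Take the vectors of $\mathcal M_P$
fixed by a small compact open subgroup. By Proposition~\ref{lift}(ii), the trace of $(z^*)^N$ on them is a constant times
$(\eta_v(z)|(\rho_M-\rho)(z)|)^N$ for all large $N$. So $z^*$ has only one eigenvalue. This proves the assertion about exponents.

Write $\mathcal M=\bigoplus m_\sigma\sigma$. By Casselman's criterion, the Aubert duals of the $\sigma$ are square integrable.
So the elliptic characters of the $\sigma$ are orthonormal. Evaluating the character of $\mathcal M$ on pseudo-coefficients of
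these duals shows that $m_\sigma$ is, up to sign, the elliptic inner product of $\prod\chi_{\eta_v}$ with the character of
$\sigma$. Bessel's inequality and Lemma~\ref{finite} give $\sum m_\sigma^2\le1$. Since $S$ is arbitrarily large, $\cA_\eta$ is
irreducible.
\end{proof}

Suppose now that $\eta$ comes from a tuple $(\eta_i)$ as in Section~\ref{intro}. Then $\eta_v|_A$ is the class of
$(0,c_v(\eta))$. At a complex place this holds up to multiplication by an integer prime to $r$, which does not affect
membership in a subgroup. The annihilator of $A_G$ is spanned by the roots $(\alpha_j/n_j,\alpha_j/n_j)$, $j\in J$. Moreover
$(0,c)\equiv(c',c')$ modulo $X$ if and only if $c'\in\sP$ and $c\equiv c'$ modulo $\sR$. So Lemmas~\ref{complex} and
\ref{finite} give
\begin{equation}\label{exist}
\cA_\eta^G\ne0\quad\Longleftrightarrow\quad c_v(\eta)\in\Omega_v(J)\ \text{ for all }v.
\end{equation}
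Taking $J=\Delta$ proves Theorem~\ref{th2}(ii).

\section{Residues of Eisenstein Series}\label{residue}

In view of \eqref{exist}, the following result proves the last part of Theorem~\ref{th2}. The residues are formed as in
\cite{K-P1} and \cite{F-G1}.

\begin{proposition}\label{cusp}
A nonzero $\cA^G_\eta$ is cuspidal if and only if $\cA_\eta^M=0$ for every proper standard Levi subgroup $M$.
\end{proposition}

\begin{proof}
Suppose that $\cA^G_\eta$ is not cuspidal, and take a minimal $M$ along which it has a nonzero constant term. This constant
term yields an irreducible cuspidal representation of $\wt M(\A)$. At almost every place its component is a subquotient of
the Jacquet module of $\Theta(\eta_v)$. By Lemma~\ref{hecke}(i), its twist by $\rho-\rho_M$ lies in $\cA^M_\eta$.

Conversely, let $M\ne G$ be minimal with $\sigma=\cA_\eta^M\ne0$. By what we have just shown, $\sigma$ is cuspidal. Put
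$\Lambda=\rho-\rho_M$, and consider the Eisenstein series $E(s)$ induced from $\sigma$ with parameter $s\Lambda$. Its cuspidal
constant terms are sums of intertwining operators $M(x,s)$, where $x\in W$ sends the simple roots of $M$ to simple roots
(\cite{M-W}, II.1.7). By the Gindikin--Karpelevich formula for covers \cite{Ga2}, $M(x,s)$ is the product of the local operators
at $S$ and of
\begin{equation}\label{GK}
\prod_{\alpha>0,\ x\alpha<0}
\frac{\zeta_F^S(\langle\rho_M+s\Lambda,\alpha_H^\vee\rangle)}{\zeta_F^S(1+\langle\rho_M+s\Lambda,\alpha_H^\vee\rangle)}.
\end{equation}

By \eqref{ps} and Proposition~\ref{irred}, each $\sigma_v$ is a subquotient of a representation induced from a tempered one,
twisted by a real exponent $\Lambda'$ in the convex hull of $W_M\rho_M$. Then $\Lambda+\Lambda'$ is in the convex hull of
$W_M\rho$. So it is positive on all positive coroots outside $M$. Hence the local operators are given by convergent integrals
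near $s=1$, and they are holomorphic and nonzero there.

At $s=1$, the order of the pole of \eqref{GK} is the number of simple roots made negative by $x$. It is largest for the longest
$x$, and for no other. So the leading Laurent coefficient of $E(s)$ is nonzero, and its only cuspidal exponent is $x\Lambda$ for
this $x$. This exponent is strictly negative. By \cite{M-W}, I.4.11, the leading coefficients are square integrable. They are not
cuspidal, and their unramified components are the $\Theta(\eta_v)$. So they lie in $\cA^G_\eta$.
\end{proof}

\section{The Condition on the Degree}\label{degree}

We now prove Theorem~\ref{th1} for $G^+$, which suffices by Section~\ref{groups}.

\begin{proposition}\label{table}
Let $F$ be totally imaginary. Then $\wt G^+(\A)$ has a cuspidal theta representation if and only if the pair $(G_0,r)$ is in the
table of Theorem~\ref{th1}.
\end{proposition}

\begin{proof}
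Write $\Omega^f$ and $\Omega^\infty$ for $\Omega_v(\Delta)$ at finite and complex places. Add a subscript $j$ when $\Delta$ is
replaced by $\Delta-\{j\}$. These groups are killed by $r$, and
$$\Omega^\infty\subset\Omega^f,\qquad\Omega_j^\infty\subset\Omega^f_j=\{c\in\Omega^f\ :\ \langle c,\omega_j^\vee\rangle\in\Z\}.$$
Call the node $j$ \emph{removable} if $\Omega_j^f=\Omega^f$ and $\Omega_j^\infty=\Omega^\infty$. If some node is removable, there
is no cuspidal theta representation, by Theorem~\ref{th2}.

In the other direction, every character of the compact group $\mu_{n_i}(\A)/\mu_{n_i}(F)$ extends to a Hecke character. So any
finitely supported family $(c_v)$ in $\Omega^f$ with sum zero comes from some $\eta$. We may put a given $c\in\Omega^\infty$ at one
complex place, and let the classes at the finite places generate $\Omega^f$. Hence a cuspidal theta representation exists provided
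that
\begin{equation}\label{suff}
\text{for some }c\in\Omega^\infty\text{ and every }j,\quad\text{either }c\notin\Omega_j^\infty\text{ or }\Omega^f_j\ne\Omega^f.
\end{equation}
We use Bourbaki's coordinates and numbering.

{\sl Type $A_{n-1}$.} The group $\Omega^f$ is cyclic of order $d=\gcd(n,r)$, and $\Omega_j^f=\Omega^f$ if and only if $d$ divides
$j$. So \eqref{suff} holds if $n$ divides $r$. A nonzero class in $\Omega^\infty$ amounts to a nontrivial translation of $\Z/r$
which preserves the multiset $\{1,\dots,n\}$. One exists only if $r$ divides $n$, and then all translations occur. So if $d<n$,
the node $d$ is removable.

Outside type $A$, the coroot of the highest root is a fundamental coweight, and its node is removable whenever $\Omega^\infty=0$.
This settles $E_8$, $F_4$ and $G_2$, and we may assume that $r$ is even in types $B$, $C$ and $D$. We use two observations in
these types.

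(a) The signed permutations $y$ which fix $\rho$ modulo $\Z^\ell$ form a reflection group. So $y\rho-\rho$ can be integral with odd
coordinate sum if and only if some coordinate of $\rho$ lies in $\frac12+\Z$.

(b) We can have $y\rho-\rho\in(\frac12+\Z)^\ell$ if and only if the multiset $\{\pm r\rho_i\}$ in $\Z/r$ is stable under adding
$r/2$. This forces $\sum\cos2\pi\rho_i=0$. A permutation of $j$ consecutive residues can add $r/2$ to each of them if and only if
$r$ divides $j$.

{\sl Type $C_\ell$.} Here $r\rho=(2\ell-1,\dots,3,1)$. By (a), $\Omega^\infty\ne0$ if and only if $r\equiv2\pmod4$ and
$r\le4\ell-2$. If the inequality is strict, the node $1$ is removable. If $r=4\ell-2$, only the first coordinate lies in
$\frac12+\Z$. So every $\Omega_j^\infty$ vanishes, and \eqref{suff} holds.

{\sl Type $B_\ell$.} Here $r\rho=(\ell,\dots,2,1)$. The vanishing in (b) reads $\sin((2\ell+1)\pi/r)=\sin(\pi/r)$. It means that
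$\ell\equiv0$ or $r/2-1$ modulo $r$, and in these cases the multiset is indeed stable. If moreover $\ell\ge r$, the node $r$ is
removable. If $\ell=r/2-1$, every $\Omega^\infty_j$ vanishes because $j<r$. This gives $r=2\ell+2$.

{\sl Type $D_\ell$.} Here $r\rho=(\ell-1,\dots,1,0)$. Since one coordinate is zero, we may use all signed permutations. Put
$m=r/2+1$. By (a), the vector class lies in $\Omega^\infty$ if and only if $\ell\ge m$, and it lies in $\Omega_j^\infty$ if and only
if $\ell-j\ge m$. As in type $B$, we find from (b) that a spin class occurs if and only if $\ell\equiv0$ or $m$ modulo $r$. In that
case $\Omega^\infty=\sP/\sR$.

Suppose that spin classes occur. If $\ell>r$, the node $r$ is removable. If $\ell=m$, that is $r=2\ell-2$, the vector class
satisfies \eqref{suff}. If $\ell=r$, a spin class satisfies \eqref{suff}: it is not in $\Omega^\infty_j$ for $j\le\ell-2$, and the
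vector class is not in $\Omega_j^f$ for $j\ge\ell-1$.

Suppose that only the vector class occurs, so that $\ell>m$. If $\ell\ge m+2$, the node $2$ is removable. If $\ell=m+1$, that is
$r=2\ell-4$, the vector class lies in $\Omega_j^\infty$ only for $j=1$. The group $\Omega^f$ is the $r$-torsion of $\sP/\sR$, and it
contains a spin class if and only if $\ell$ is even. So \eqref{suff} holds for even $\ell$, and the node $1$ is removable for odd
$\ell$.

{\sl Types $E_6$ and $E_7$.} Suppose that $\Omega^\infty\ne0$. Then the sum of $e^{2\pi i\langle\rho,y\rangle}$ over the Weyl orbit of
a minuscule coweight equals a nontrivial multiple of itself, so it vanishes. Up to a root of unity, this sum is the value at
$z=e^{2\pi i/r}$ of the polynomial
$$\frac{(1-z^9)(1-z^{12})}{(1-z)(1-z^4)},\qquad\text{respectively}\qquad
\frac{(1-z^{10})(1-z^{14})(1-z^{18})}{(1-z)(1-z^5)(1-z^9)}.$$
Hence $r\in\{3,6,9,12\}$ for $E_6$, and $r\in\{2,6,10,14,18\}$ for $E_7$.

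The group $\sP/\sR$ is generated by $\frac13(\alpha_1+2\alpha_3+\alpha_5+2\alpha_6)$, respectively
$\frac12(\alpha_2+\alpha_5+\alpha_7)$. By the classical cases, this class comes from the subdiagram $A_5$ if $r=3,6$, and from the
subdiagram $D_6$ if $r=2,6,10$. The remaining node is then removable.

In the other four cases $r$ exceeds the Coxeter number of every connected proper subdiagram. By the computations above, every
$\Omega_j^\infty$ then vanishes. Move $\rho$ into the fundamental alcove. Its Kac coordinates are all $1$ for $r=12$ and $r=18$. For
$r=9$ and $r=14$ they are $0$ at the branch node and $1$ elsewhere. These points are fixed by the action of $\sP/\sR$ on the alcove.
So $\Omega^\infty\neq0$, and \eqref{suff} holds.
\end{proof}

It remains to treat fields with a real place. Then $r\le2$, and the only entry of the table is $A_1$ with $r=2$. Cuspidal theta
representations exist in this case by \cite{G-PS}. For $r=1$ a theta representation is a character, so it is not cuspidal. The next
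result therefore completes the proof of Theorem~\ref{th1}.

\begin{proposition}\label{real}
Let $r=2$ and $\ell\ge2$. Then $\wt G^+(\A)$ has no cuspidal theta representation, over any number field.
\end{proposition}

\begin{proof}
By Gomez, Gourevitch and Sahi \cite{G-G-S}, a cuspidal representation has a nonzero Fourier coefficient attached to a nilpotent
element $e\in\mathfrak g(F)$ which lies in no proper Levi subalgebra defined over $F$. By \cite{Pa}, $e$ lies in the closure of the
wave front set of the local component at a large finite place. For local theta representations, this set was determined by
Karasiewicz, Okada and Wang \cite{K-O-W}; the orbits are tabulated in \cite{G-L-T}. For $r=2$ the orbit has all parts at most $2$ in
types $A$ and $B$, and has the form $(3\,2^{2a}1^b)$ in type $D$. It is minimal in types $C$ and $F_4$, and it is $\wt A_1$, $3A_1$,
$4A_1$, $4A_1$ in types $G_2$, $E_6$, $E_7$, $E_8$.

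So the Jacobson--Morozov grading of $e$ has $\mathfrak g_4=0$. Thus $\mathfrak g_2$ is an abelian nilradical in the split reductive
algebra $\mathfrak g_{-2}+\mathfrak g_0+\mathfrak g_2$. By the usual diagonalization in an abelian nilradical, $e$ is conjugate over $F$
to a sum of root vectors for strongly orthogonal roots. For orbits in the closure of those listed, the number of these roots is at most
$(\ell+1)/2$ in types $A$ and $B$, at most $\ell/2+1$ in type $D$, at most $4$ in type $E$, and at most $1$ otherwise. This is less than
$\ell$. So $e$ lies in a proper Levi subalgebra, which is a contradiction.
\end{proof}

We conclude by comparing with the conditions of \cite{F-G1}. Let $F$ be totally imaginary and $G_0=SL_n$. The subgroup
$SL_n\rtimes\omega_1^\vee(\Gm)$ of $G^+$ is $GL_n$, and the cover restricts to the Kazhdan--Patterson cover with $c=0$. The proof of
Lemma~\ref{restrict} applies to this pair of groups. It links a cuspidal theta representation attached to $\chi$, normalized to be
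trivial on $\mathbb{R}_{>0}$, to a cuspidal $\cA_\eta$ with $\eta_1=\chi$. The order of $c_v(\eta)\in\Z/n$ is the order of $\chi_v$ on
$\mu_r$. If this order is $1$ at every complex place, Theorem~\ref{th2}(iii) says that $n$ is the order of $\chi$ on $\mu_r(\A)$. If not,
then $\Omega^\infty\ne0$, so $r$ divides $n$, and hence $n=r$. In both cases $n$ is a divisor of $r$ determined by $\chi$, and $\chi$ is not
an $r$-th power.

\end{document}
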